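\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[Theorem]{Definition}
\newtheorem{remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rdd}{\mathbb{R}^{d\times d}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sD}{\mathsf{D}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Ent}{Ent}
\numberwithin{equation}{section}

\begin{document}

\title[Quasiconvex elastodynamics: hydrodynamic limit]{Quasiconvex elastodynamics: the hydrodynamic limit of an anharmonic crystal}
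\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The equations of nonlinear adiabatic thermoelasticity are derived, in every dimension $d\geq2$ and at positive temperature, from Newton's equations for a lattice of atoms perturbed by rare collisions which conserve momentum and energy. The interaction has quadratic growth and need not be convex. Every hyperbolic scaling limit is shown to be a global measure-valued solution for the constitutive law of equilibrium statistical mechanics, whose free energy is quasiconvex. For well-prepared data, the lattice converges to any classical solution along which the free energy is smooth and strongly quasiconvex.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq2$, let $Q=\R^d/\Z^d$ and, for a finite $T>0$, let $Q_T=(0,T)\times Q$. The motion of an elastic body which does not conduct heat is described by the conservation laws
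\begin{equation}\label{eq:cl}
\begin{aligned}
\partial_tF-\nabla u&=0,\\
\partial_tu-\dv S(F,e)&=0,\\
\partial_t\big(e+\tfrac12|u|^2\big)-\dv\big(S(F,e)^Tu\big)&=0.
\end{aligned}
\end{equation}
Here $F=\nabla y$ and $u=\partial_ty$ are the gradient and the velocity of the deformation $y$, and $e$ is the internal energy. The stress $S$ and the inverse temperature $\beta$ derive from an entropy $s(F,e)$ through $ds=\beta(de-S:dF)$. Classical solutions satisfy $\partial_ts=0$. If their entropy is initially uniform, they solve the equations of elastodynamics
\begin{equation}\label{eq:wave}
\partial_t^2y-\dv DW(\nabla y)=0,
\end{equation}
where $W$ is the internal energy at that value of the entropy.

Convexity of $W$ is too restrictive for a frame-indifferent material. Koumatos \& Spirito \cite{KS} discovered that strong quasiconvexity can take its place in the relative entropy method \cite{Daf}, and proved weak-strong uniqueness for measure-valued solutions of \eqref{eq:wave}. Their theorem was extended to \eqref{eq:cl} in \cite{GVK}. In these works quasiconvexity is a postulate carried over from statics, and the measure-valued solutions come from regularising the equations. This leaves a more basic question: is the motion of a solid, regarded as a collection of atoms, governed by these equations and by a quasiconvex energy? The status of elasticity with respect to atomistic models is one of the open problems listed by Ball \cite{Ball}. The purpose of this article is to answer the question for a general class of anharmonic lattices with weak conservative noise.

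At zero temperature, \eqref{eq:wave} has been obtained from lattice dynamics for smooth data by E \& Ming \cite{EM} and Ortner \& Theil \cite{OT}. At positive temperature the atomic vibrations carry energy of order one and change the constitutive law. The reference result in that regime is the derivation of the Euler equations of gas dynamics by Olla, Varadhan \& Yau \cite{OVY}. They add a weak conservative noise to the Hamiltonian dynamics and assume that the solution is smooth and avoids phase transitions. For solids, the analogous theorem was proved for one-dimensional chains by Braxmeier-Even \& Olla \cite{BO}, using the ergodic theorem of Fritz, Funaki \& Lebowitz \cite{FFL}; see also \cite{MO} for isothermal chains.

In several dimensions, Koteck\'y \& Luckhaus \cite{KL} constructed the equilibrium free energy and proved that it is quasiconvex. Adams, Buchholz, Koteck\'y \& M\"uller \cite{ABKM} established its regularity and local convexity properties at low temperature and small strain. Hydrodynamic limits are known for scalar overdamped models, which lead to parabolic equations, when the potential is strictly convex \cite{FS} or a suitable perturbation of such a potential \cite{DNV}. We know of no earlier derivation of \eqref{eq:cl} for an anharmonic lattice with $d\geq2$, even for convex potentials.

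Two obstacles appear when $d\geq2$. First, the Gibbs states are no longer product measures, and for non-convex potentials they need not be unique at a given strain and temperature \cite{BK}. We show that, in every shift-invariant Gibbs state, the mean stress is nevertheless the derivative of the free energy. Second, the method of Yau \cite{Yau} compares the particle system with a Gibbs measure tilted by slowly varying Lagrange multipliers. Such a measure concentrates on the minimisers of the tilted free energy, and without convexity the desired profile need not be one of them. We use no comparison measure. We pass to the limit first, arrive at a measure-valued solution, and then argue in the manner of \cite{KS}.

There are accordingly two main results. Theorem \ref{teo:mv} states that every scaling limit of the lattice is a measure-valued solution of \eqref{eq:cl}. It holds for all times and temperatures and assumes nothing about the thermodynamics. Theorem \ref{teo:main} gives convergence to a classical solution, provided that the free energy is $C^3$ and strongly quasiconvex near the states visited by that solution. This proviso is the counterpart of the absence of phase transitions in \cite{OVY}. We verify it for a class of non-convex, frame-indifferent spring potentials at high temperature; in general it remains a hypothesis. As in \cite{OVY,BO}, we cannot dispense with the noise, but it suffices that the number of collisions per atom in macroscopic time diverges, however slowly.

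The plan is the following. Section \ref{sec:prelim} fixes the notation. Section \ref{sec:model} introduces the lattice, its thermodynamic functions and the notion of solution. In Section \ref{sec:main} the two theorems are stated and deduced from two propositions, which are proved in Sections \ref{sec:equil} and \ref{sec:garding}. Section \ref{sec:example} constructs well-prepared data and treats the spring potentials.

\section{Notation and Preliminaries}\label{sec:prelim}

\subsection{Notation}
The standard basis of $\R^d$ is $\be_1,\dots,\be_d$, and repeated indices $\alpha$ are summed. We put $B_L=\{0,\dots,L-1\}^d$ and write $\Av_L$ for the average over $z\in B_L$. For a concave function of $\beta$, $\partial_\beta$ denotes the superdifferential, or the derivative when this exists. If differentiable concave functions converge pointwise on an open convex set, then the limit points of their gradients are supergradients of the limit.

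The entropy of a probability density $\rho$ is $\Ent(\rho)=-\int\rho\log\rho$. For any other probability density $\pi$,
\begin{equation}\label{eq:gibbs}
\Ent(\rho)\leq-\int\rho\log\pi .
\end{equation}

\subsection{Quasiconvexity}
\begin{definition}
A continuous $W:\Rdd\to\R$ is quasiconvex at $F$ if
\[
\int_{(0,1)^d}\big[W(F+\nabla\ph)-W(F)\big]\,dx\geq c_0\int_{(0,1)^d}|\nabla\ph|^2dx
\]
holds with $c_0=0$ for all $\ph\in C_c^\infty((0,1)^d;\R^d)$. It is strongly quasiconvex at $F$ if this holds with some $c_0>0$.
\end{definition}
Under quadratic growth, the inequality extends to $H^1$ maps vanishing on the boundary of any cube. A function which is quasiconvex everywhere is rank-one convex, and hence convex in each entry of $F$.

\subsection{Shift-invariant measures}
Let $\mathcal X$ be the space of configurations $(q_z,p_z)_{z\in\Z^d}$ with $q_z,p_z\in\R^d$, where $q$ is taken modulo constants. We give it the product topology and denote the shifts by $\tau_z$. A function on $\mathcal X$ is \emph{local} if it depends on finitely many sites. If $\mu$ is a shift-invariant probability measure and $g\in L^r(\mu)$, $1\leq r<\infty$, the ergodic theorem provides the limit
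\[
[g]:=\lim_{L\to\infty}\Av_L\,g\circ\tau_z
\]
almost surely and in $L^r(\mu)$. It is the conditional expectation of $g$ given the shift-invariant events. We write $\mu(g)$ for $\int g\,d\mu$.

\section{The Lattice and the Definition of Measure-Valued Solutions}\label{sec:model}

\subsection{The dynamics}
Fix a finite set $\mathcal R\subset\Z^d$ containing $\be_1,\dots,\be_d$. The atom labelled $z$ has position $q_z$ and momentum $p_z$. Let $\delta q_z=(q_{z+a}-q_z)_{a\in\mathcal R}$, and let $\nabla q_z$ be the matrix with columns $q_{z+\be_\alpha}-q_z$. The potential $V:(\R^d)^{\mathcal R}\to\R$ is required to satisfy
\begin{itemize}
\item[(H1)] $V\in C^2$ and $|D^2V|\leq K$;
\item[(H2)] $V(\xi)\geq1+c|\xi|^2$ for some $c>0$.
\end{itemize}
The constant $1$ is a normalisation. Many-body, multi-well and frame-indifferent potentials are all allowed. Note that $|DV|^2\leq CV$. With $V_a=\partial V/\partial\xi_a$, the energy, force, stress and energy current at $z$ are
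\begin{align*}
E_z&=\tfrac12|p_z|^2+V(\delta q_z),&
f_z&=\sum_a\big(V_a(\delta q_z)-V_a(\delta q_{z-a})\big),\\
\sigma_z&=\sum_aV_a(\delta q_z)\otimes a,&
J_z&=\sum_a\big(V_a(\delta q_z)\cdot p_{z+a}\big)\,a .
\end{align*}
The locally conserved quantities are $U_z=(\nabla q_z,p_z,E_z)$.

Fix $F_*\in\Rdd$ and consider configurations for which $q_z-F_*z$ and $p_z$ are $N$-periodic. In macroscopic time, Newton's equations read
\[
\dot q_z=Np_z,\qquad\dot p_z=Nf_z .
\]
In addition, each nearest-neighbour bond $b=\{z,z'\}$ of the discrete torus undergoes collisions at the times of an independent Poisson process of rate $r_N$. A collision preserves $p_z+p_{z'}$ and multiplies $p_z-p_{z'}$ by an independent Haar-distributed element of $O(d)$. It therefore conserves momentum and energy. We assume that
\begin{itemize}
\item[(H3)] $r_N\to\infty$ and $r_N\leq N$.
\end{itemize}
If $\Pi_b$ denotes the average over one collision on $b$, the generator is $N\cL+r_N\cS$, where
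\[
\cL=\sum_z\big(p_z\cdot\partial_{q_z}+f_z\cdot\partial_{p_z}\big),\qquad\cS=\sum_b(\Pi_b-1).
\]
We write $\EE$ for the expectation and $\rho^N_t$ for the density of the process on $\R^{2dN^d}$. Concerning the initial law, we assume that
\begin{itemize}
\item[(H4)] $\displaystyle\sup_N\EE\Av_N\big(E_z(0)+|q_z(0)/N|^2\big)<\infty$ and $\displaystyle s^{\rm in}:=\liminf_{N\to\infty}N^{-d}\Ent(\rho^N_0)>-\infty$.
\end{itemize}
Since the total energy is conserved, the first bound persists uniformly on $[0,T]$.

\subsection{The constitutive law}
Let $B_L^\circ$ consist of the sites whose $\ell^\infty$-distance from $\Z^d\setminus B_L$ exceeds $\max_{a\in\mathcal R}|a|_\infty$. A position $q_{z'}$ with $z'\in B_L^\circ$ enters $V(\delta q_z)$ only if $z\in B_L$. For $\beta>0$ define
\[
H_L(q)=\sum_{z\in B_L}V(\delta q_z),\qquad
\psi_L(q,\beta)=-L^{-d}\log\int\exp\big(-\beta H_L(q+\phi)\big)\,d\phi ,
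\]
where the integral runs over all $\phi$ supported in $B_L^\circ$. We identify a matrix $F$ with the configuration $z\mapsto Fz$ and set
\[
\psi(F,\beta)=\lim_{L\to\infty}\psi_L(F,\beta),\qquad
\Psi(F,\beta)=\psi(F,\beta)+\frac d2\log\frac\beta{2\pi}.
\]
Thus $\Psi/\beta$ is the Helmholtz free energy per atom.

\begin{lemma}\label{lem:thermo}
The limit $\psi$ exists locally uniformly. The function $\Psi$ is quasiconvex and continuously differentiable in $F$, and strictly concave in $\beta$. For $\beta,\beta'$ in a compact subset of $(0,\infty)$, we have $-C\leq\Psi(F,\beta)\leq C(1+|F|^2)$ and
\[
|\Psi(F,\beta)-\Psi(F',\beta')|\leq C(1+|F|+|F'|)|F-F'|+C(1+|F|^2)|\beta-\beta'| .
\]
\end{lemma}

The existence and quasiconvexity of the limit go back to \cite{KL}, and the argument for differentiability is in the spirit of \cite{BKK}. A short proof is included in Section \ref{sec:equil}.

Let $\mathcal O$ be the set of pairs $(F,e)$ with $e\in\partial_\beta\Psi(F,\beta)$ for some $\beta>0$. By strict concavity, this $\beta=\beta(F,e)$ is unique. The entropy and, on $\mathcal O$, the stress are
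\begin{equation}\label{eq:law}
s(F,e)=\inf_{\beta>0}\big(\beta e-\Psi(F,\beta)\big),\qquad
S(F,e)=\frac{D_F\Psi(F,\beta(F,e))}{\beta(F,e)} .
\end{equation}
From now on \eqref{eq:cl} is understood with this constitutive law. In the variables $U=(F,u,E)$, with $e=E-\frac12|u|^2$, it takes the form
\[
\partial_tU=\partial_\alpha A_\alpha(U),\qquad A_\alpha(U)=(u\otimes\be_\alpha,\ S\be_\alpha,\ u\cdot S\be_\alpha).
\]

\subsection{Measure-valued and classical solutions}
\begin{definition}\label{def:mv}
A measure-valued solution of \eqref{eq:cl}, with initial data a vector measure $U^{\rm in}$ and initial entropy $s^{\rm in}$, is a triple $(\nu,\gamma,\kappa)$ with the following properties.
\begin{enumerate}
\item \emph{Integrability}\\
$(\nu_{t,x})$ is a measurable family of probability measures carried by the states with $(F,e)\in\mathcal O$ and $|F|^2+|S|^2\leq Ce$. The measure $\gamma=\gamma_t\,dt$ is nonnegative, $\kappa$ is a vector measure with $|\kappa|\leq C\gamma$, and $\int_Q\langle\nu_{t,x},E\rangle\,dx+\gamma_t(Q)$ is essentially bounded.
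\item \emph{Equations}\\
For every $\zeta=(\zeta^F,\zeta^u,\zeta^E)\in C^1([0,T]\times Q)$ vanishing at $t=T$,
\[
\int_Q\zeta(0)\cdot dU^{\rm in}+\int_{Q_T}\langle\nu,\partial_t\zeta\cdot U-\partial_\alpha\zeta\cdot A_\alpha\rangle\,dxdt
+\int\partial_t\zeta^Ed\gamma-\int\nabla\zeta^E\cdot d\kappa=0 .
\]
\item \emph{Entropy inequality}\\
For almost every $t$, $\int_Q\langle\nu_{t,x},s\rangle\,dx\geq s^{\rm in}$.
\end{enumerate}
\end{definition}
The measures $\gamma$ and $\kappa$ record concentrations of the energy and of its current.

\begin{definition}\label{def:stable}
A pair $(F,\beta)$ is \emph{stable} if it has a neighbourhood on which $\Psi$ is $C^3$ and such that, for all $(F',\beta')$ in it, $\Psi(\cdot,\beta')$ is strongly quasiconvex at $F'$ with a common constant.

A \emph{stable classical solution} consists of $\bar y\in C^2([0,T]\times\R^d;\R^d)$, with $\bar y-F_*x$ periodic, and a positive $\bar\beta\in C^1([0,T]\times Q)$, such that all values of $(\nabla\bar y,\bar\beta)$ are stable and
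\[
\bar F=\nabla\bar y,\qquad\bar u=\partial_t\bar y,\qquad\bar e=\partial_\beta\Psi(\bar F,\bar\beta)
\]
solve \eqref{eq:cl}. We write $\bar U=(\bar F,\bar u,\bar e+\frac12|\bar u|^2)$.
\end{definition}

\section{Main results}\label{sec:main}

Let $U^L_z$ be the average of $U_{z'}$ over $z'\in z+B_L$.

\begin{Theorem}\label{teo:mv}
Assume {\rm(H1)--(H4)}. Every sequence $N\to\infty$ has a subsequence along which the measures $\EE\Av_NU_z(0)\delta_{z/N}$ converge weakly-$*$ to some $U^{\rm in}$ and, for all bounded continuous $g$,
\begin{equation}\label{eq:generate}
\lim_{L\to\infty}\lim_{N\to\infty}\int_0^T\EE\Av_N\,g\big(t,z/N,U^L_z(t)\big)\,dt=\int_{Q_T}\langle\nu_{t,x},g(t,x,\cdot)\rangle\,dxdt,
\end{equation}
where $(\nu,\gamma,\kappa)$ is a measure-valued solution of \eqref{eq:cl}, \eqref{eq:law} with data $U^{\rm in}$ and $s^{\rm in}$.
\end{Theorem}

Given a stable classical solution, put
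\[
m_N(t)=\EE\Av_N\Big|\frac{q_z(t)}N-\bar y\Big(t,\frac zN\Big)\Big|^2 .
\]
We call the initial laws \emph{well prepared} if
\begin{equation}\label{eq:prepared}
m_N(0)\to0,\qquad\EE\Av_NU_z(0)\delta_{z/N}\overset{*}{\rightharpoonup}\bar U(0)\,dx,\qquad s^{\rm in}\geq\int_Qs(\bar F,\bar e)(0,x)\,dx .
\end{equation}

\begin{Theorem}\label{teo:main}
Assume {\rm(H1)--(H4)}. Let $(\bar y,\bar\beta)$ be a stable classical solution on $[0,T]$ and let the initial laws be well prepared. Then $m_N\to0$ uniformly on $[0,T]$ and, for every $\zeta\in C^1(Q)$,
\begin{equation}\label{eq:lln}
\lim_{N\to\infty}\sup_{t\leq T}\EE\Big|\Av_N\zeta(z/N)U_z(t)-\int_Q\zeta\,\bar U(t)\,dx\Big|=0 .
\end{equation}
\end{Theorem}

\begin{remark}
Well-prepared laws exist for every stable classical solution (Lemma \ref{lem:data}). Nothing is assumed about $\Psi$ away from the range of the solution, so the material may have phase transitions elsewhere. If the initial entropy is uniform, the limit $\bar y$ solves \eqref{eq:wave}.
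\end{remark}

Both proofs use the statistics seen from a typical atom. Writing $\omega(t)$ for the configuration at time $t$, define measures on $[0,T]\times Q\times\mathcal X$ by
\[
\int g\,d\cM_N=\int_0^T\EE\Av_N\,g\big(t,z/N,\tau_z\omega(t)\big)\,dt .
\]
The energy bound makes them tight. Along a subsequence, they converge weakly to a measure $dt\,dx\,\mu_{t,x}$, and almost every $\mu_{t,x}$ is a shift-invariant probability measure. We may also assume that, for continuous $\zeta=\zeta(t,x)$,
\[
\int\zeta E_z\,d\cM_N\to\int_{Q_T}\zeta\,\mu_{t,x}(E_0)\,dxdt+\int\zeta\,d\gamma ,
\]
where $\gamma\geq0$ does not depend on $z$. Conservation of energy gives $\gamma=\gamma_t\,dt$ and $\int_Q\mu_{t,x}(E_0)dx+\gamma_t(Q)\leq C$.

Suppose that $g$ is continuous and $g\leq C+\sum c_zE_z$, a finite sum with $c_z\geq0$. Fatou's lemma for the difference of the two sides yields
\begin{equation}\label{eq:fatou}
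\limsup_{N\to\infty}\int\zeta g\,d\cM_N\leq\int_{Q_T}\zeta\,\mu_{t,x}(g)\,dxdt+\Big(\sum c_z\Big)\int\zeta\,d\gamma .
\end{equation}
Here $\zeta\geq0$ is continuous or is the indicator of a time interval. In particular, continuous local functions of linear growth pass to the limit with no defect.

On $\mathcal X$ we define the random variables
\[
U=(F,u,E)=[U_0],\qquad\theta=\frac{[|p_0|^2]-|u|^2}d,\qquad e=E-\tfrac12|u|^2=\tfrac d2\theta+[V],
\]
where $[V]=[V(\delta q_0)]$. We let $\nu_{t,x}$ be the law of $U$ under $\mu_{t,x}$. Then \eqref{eq:generate} follows from the ergodic theorem. The next two propositions are proved in Sections \ref{sec:equil} and \ref{sec:garding}.

\begin{proposition}\label{prop:equil}
Assume {\rm(H1)--(H4)}.
\begin{itemize}
\item[(a)] For almost every $t$, $\int_Q\langle\nu_{t,x},s\rangle\,dx\geq s^{\rm in}$.
\item[(b)] For almost every $(t,x)$, we have $(F,e)\in\mathcal O$ and $[\sigma_0]=S(F,e)$ almost surely under $\mu_{t,x}$. Moreover, $\mu_{t,x}(J_0)=\langle\nu_{t,x},S^Tu\rangle$.
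\end{itemize}
\end{proposition}

In the setting of Theorem \ref{teo:main}, the functions $m_N$ are bounded and equi-Lipschitz, so we may assume that they converge uniformly to some $m$. With barred quantities evaluated at $(t,x)$, put
\[
G_{t,x}(\xi)=\Psi(\bar F+\xi,\bar\beta)-\Psi(\bar F,\bar\beta)-D_F\Psi(\bar F,\bar\beta):\xi .
\]

\begin{proposition}\label{prop:garding}
In the setting of Theorem \ref{teo:main}, for almost every $t$,
\[
\int_Q\langle\nu_{t,x},|F-\bar F|^2\rangle\,dx\leq C_1\int_Q\langle\nu_{t,x},G_{t,x}(F-\bar F)\rangle\,dx+C_0\,m(t).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{teo:mv}]
Direct computation gives $\cL\nabla q_z=\nabla p_z$, $\cL p_z=f_z$ and
\[
\cL E_z=\sum_a\big(V_a(\delta q_z)\cdot p_{z+a}-V_a(\delta q_{z-a})\cdot p_z\big),\qquad
\cS U_z=\big(0,\tfrac12\Delta p_z,\tfrac14\Delta|p_z|^2\big),
\]
where $\Delta$ is the lattice Laplacian. Let $\zeta$ be smooth and vanish at $t=T$. Summation by parts and the energy bound give
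\begin{multline*}
\EE\Av_N\zeta(0,z/N)\cdot U_z(0)\\
+\int\Big(\partial_t\zeta\cdot U_0-\partial_\alpha\zeta\cdot(p_0\otimes\be_\alpha,\sigma_0\be_\alpha,J_0\cdot\be_\alpha)\Big)d\cM_N
=O\Big(\frac1N+\frac{r_N}{N^2}\Big).
\end{multline*}
The functions $\nabla q_0$, $p_0$ and $\sigma_0$ have linear growth. Since $|J_0|\leq C(E_0+\sum_aE_a)$, inequality \eqref{eq:fatou} shows that, along a further subsequence, the defect $\kappa$ of $J_0$ satisfies $|\kappa|\leq C\gamma$. Proposition \ref{prop:equil} now gives (2) and (3) of Definition \ref{def:mv}. The bound $|F|^2+|S|^2\leq C[V]\leq Ce$ follows from Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}]
It suffices to prove the conclusions along a subsequence chosen as above. We measure the distance from the classical solution by
\[
\mathsf d=|u-\bar u|^2+|F-\bar F|^2+\min\{|e-\bar e|^2,|e-\bar e|\},\qquad
\mathcal D(t)=\int_Q\langle\nu_{t,x},\mathsf d\rangle\,dx+\gamma_t(Q).
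\]

\underline{Step 1}: \emph{The relative entropy inequality.}
Near stable states, $\partial_\beta^2\Psi\leq-d/(2\beta^2)$. By the implicit function theorem, $\beta(F,e)$, $A_\alpha$ and $\eta(U):=-s(F,e)$ are defined and $C^2$ near the range of $\bar U$. There
\[
D\eta=(\beta S,\beta u,-\beta),\qquad D\eta\,DA_\alpha=0 .
\]
Hence $\partial_t\eta(\bar U)=0$. Differentiating the second identity shows that $D^2\eta\,DA_\alpha$ is symmetric, so $\bar\Lambda=D\eta(\bar U)$ satisfies $\partial_t\bar\Lambda=DA_\alpha(\bar U)^T\partial_\alpha\bar\Lambda$. Define
\[
\eta_{\rm rel}=\eta(U)-\eta(\bar U)-\bar\Lambda\cdot(U-\bar U),\qquad
\mathcal H(t)=\int_Q\langle\nu_{t,x},\eta_{\rm rel}\rangle\,dx+\int_Q\bar\beta\,d\gamma_t .
\]
The entropy inequality and \eqref{eq:prepared} give $\int_Q\langle\nu_{t,x},\eta\rangle\,dx\leq\int_Q\eta(\bar U(t))\,dx$. Test the difference of the equations for $\nu$ and $\bar U$ with $\bar\Lambda$ times an approximation of the indicator of $[0,t]$. The initial terms cancel, and for almost every $t$ we obtain
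\begin{multline*}
\mathcal H(t)\leq\int_0^t\!\!\int_Q\partial_\alpha\bar\Lambda\cdot\big\langle\nu,A_\alpha(U)-A_\alpha(\bar U)-DA_\alpha(\bar U)(U-\bar U)\big\rangle\,dxd\tau\\
+C\int_0^t\gamma_\tau(Q)\,d\tau .
\end{multline*}
The function in the bracket is bounded by $C\mathsf d$. For $U$ near $\bar U$ this is Taylor's formula. For the other $U$ it follows from $|S|^2\leq Ce$ and $\mathsf d\geq c(1+|u|^2+|F|^2+e)$. Therefore
\begin{equation}\label{eq:H}
\mathcal H(t)\leq C\int_0^t\mathcal D(\tau)\,d\tau .
\end{equation}

\underline{Step 2}: \emph{Coercivity.}
Using $s(\bar F,\bar e)=\bar\beta\bar e-\Psi(\bar F,\bar\beta)$, we find
\[
\eta_{\rm rel}=\tfrac12\bar\beta|u-\bar u|^2+G_{t,x}(F-\bar F)+\Gamma,\qquad
\Gamma:=\bar\beta e-s(F,e)-\Psi(F,\bar\beta)\geq0 .
\]
For $|b|\leq b_0$, with $b_0$ small, insert $\beta=\bar\beta-b$ in the definition of $s$. This gives
\[
\Gamma\geq be+\Psi(F,\bar\beta-b)-\Psi(F,\bar\beta)\geq b(e-\bar e)-Cb^2-C|F-\bar F|^2 .
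\]
The last inequality follows from Taylor's formula when $F$ is near $\bar F$, and from Lemma \ref{lem:thermo} otherwise. Optimising in $b$, we get
\[
\min\{|e-\bar e|^2,|e-\bar e|\}\leq C\big(\Gamma+|F-\bar F|^2\big).
\]
Together with Proposition \ref{prop:garding}, this yields
\begin{equation}\label{eq:coercive}
c\,\mathcal D(t)\leq\mathcal H(t)+Cm(t).
\end{equation}

\underline{Step 3}: \emph{The lower order term.}
Let $w_z=q_z/N-\bar y(t,z/N)$. Then
\[
\dot m_N=2\,\EE\Av_Nw_z\cdot\big(p_z-\bar u(t,z/N)\big),\qquad\EE\Av_N|\nabla w_z|^2\leq CN^{-2}.
\]
Thermal fluctuations prevent $p_z-\bar u$ from being small. However, the gradient bound allows us to replace $p_z$ by its average $p^L_z$ over $z+B_L$, with an error $O(L/N)$. Thus
\[
\dot m_N\leq m_N+\EE\Av_N|p^L_z-\bar u(t,z/N)|^2+CL/N .
\]
Since $|p_0^L-\bar u|^2\leq C+4\Av_LE_z$, we may integrate in time, apply \eqref{eq:fatou} and then let $L\to\infty$. The result is
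\begin{equation}\label{eq:m}
m(t)\leq C\int_0^t(m+\mathcal D)\,d\tau .
\end{equation}

\underline{Step 4}: \emph{Conclusion.}
By \eqref{eq:H}--\eqref{eq:m} and Gr\"onwall's inequality, $m=0$, $\gamma=0$ and $\nu=\delta_{\bar U}$. Then \eqref{eq:fatou} gives
\[
\lim_{L\to\infty}\limsup_{N\to\infty}\int|U_0^L-\bar U|\,d\cM_N=0 .
\]
So $X_N(t)=\Av_N\zeta(z/N)U_z(t)$ satisfies $\int_0^T\EE|X_N-\int_Q\zeta\bar U|\,dt\to0$. Between collisions, $|\dot X_N|\leq C\Av_NE_z$. A collision on $\{z,z'\}$ changes $X_N$ by at most $CN^{-d-1}(E_z+E_{z'})$ and occurs at rate $r_N\leq N$. Hence $\EE|X_N(t)-X_N(t')|\leq C|t-t'|$, and \eqref{eq:lln} follows.
\end{proof}

\section{Local equilibrium without convexity}\label{sec:equil}

We begin with the equilibrium results, which do not involve the dynamics. Let $\|q\|_L^2=\Av_L|\delta q_z|^2$.

\begin{lemma}\label{lem:finite}
The function $\psi_L$ is concave in $\beta$, and $\psi_L(q,\beta)-\frac12\beta K\|q\|_L^2$ is concave in $q$. Uniformly in $L$, and for $\beta,\beta'$ in a compact subset of $(0,\infty)$,
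\begin{gather}
-C\leq\psi_L(q,\beta)\leq C(1+\|q\|_L^2),\label{eq:bounds}\\
|\psi_L(q,\beta)-\psi_L(q',\beta')|\leq C(1+\|q\|_L+\|q'\|_L)\|q-q'\|_L+C(1+\|q\|_L^2)|\beta-\beta'|.\label{eq:lip}
\end{gather}
\end{lemma}

\begin{proof}
The second derivative of $L^d\psi_L$ in $\beta$ is minus a variance. Its Hessian in $q$ is the Gibbs average of $\beta D^2H_L$ minus a covariance. This proves the concavity statements.

For the upper bound in \eqref{eq:bounds}, restrict each $\phi_z$ to $[0,1]^d$. For the lower bound, use $H_L(q)\geq c\sum_{z\in B_L^\circ}|q_{z+\be_1}-q_z|^2$ and take these differences as integration variables. This change of variables is triangular and preserves volume. Finally, a concave function bounded by $M$ on a ball of radius $2R$ is $2M/R$-Lipschitz on the concentric ball of radius $R$. This gives \eqref{eq:lip}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:thermo}]
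Fix $\ph\in C_c^\infty((0,1)^d;\R^d)$ and let $q^*_z=Fz+M\ph(z/M)$. For large $M$, $q^*_z=Fz$ outside $B_M^\circ$. Place $\lfloor M/L\rfloor^d$ disjoint translates of $B_L$ in $B_M$, in a regular array. In the integral defining $\psi_M(F,\beta)$, restrict each position outside the interiors of these boxes to $q^*_z+[0,1]^d$. The integral over the remaining positions factorises over the boxes.

On the box with corner $z_0$, extend the boundary data by $q^*$. The resulting configuration is within $O(L^{-1/2}+L/M)$ of $F+\nabla\ph(z_0/M)$ in the seminorm $\|\cdot\|_L$. The sites belonging to no box contribute energy $O(LM^{d-1})$. By \eqref{eq:lip},
\[
\limsup_{M\to\infty}\psi_M(F,\beta)\leq\int_{(0,1)^d}\psi_L(F+\nabla\ph(x),\beta)\,dx+CL^{-1/2}.
\]
Taking $\ph=0$ shows that the limit exists, and it is locally uniform by \eqref{eq:lip}. Letting $L\to\infty$ then gives quasiconvexity. The bounds and the concavity properties pass to the limit, and the term $\frac d2\log\beta$ makes $\Psi$ strictly concave.

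As a function of each entry of $F$, $\psi$ is both convex and semiconcave, so its partial derivatives exist. The concave function $\psi-\frac12\beta K\sum_a|Fa|^2$ thus has a unique supergradient at every point, and is therefore $C^1$ in $F$.
\end{proof}

The next lemma says that boundary data drawn from a shift-invariant measure have the same free energy as affine data. Recall that $F=[\nabla q_0]$ is random.

\begin{lemma}\label{lem:affine}
Let $\mu$ be shift-invariant with $\mu(E_0)<\infty$. For all $A\in\Rdd$ and $\beta>0$,
\[
\psi_L(q+A,\beta)\to\psi(F+A,\beta)\quad\text{in }L^1(\mu).
\]
\end{lemma}

\begin{proof}
Let $w_z=q_z-Fz$, normalised to have mean zero on $B_L$, and let $w^\ell_z$ be its average over $z+B_\ell$. Then $\mu(|w_z-w_z^\ell|^2)\leq C\ell^2$. By the ergodic theorem, $\eps_\ell:=\mu(|\nabla w^\ell_z|^2)\to0$. Poincar\'e's inequality gives $\mu(\Av_L|w_z|^2)\leq C\ell^2+CL^2\eps_\ell$ for every $\ell$, and hence $\mu(\Av_L|w_z|^2)=o(L^2)$.

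Let $\chi$ be a cut-off with Lipschitz constant $C/(\eps L)$ which equals $1$ outside $B_L^\circ$ and vanishes at distance more than $\eps L$ from $\Z^d\setminus B_L$. Then
\[
\psi_L(q+A,\beta)=\psi_L(F+A+\chi w,\beta).
\]
Since $\mu(|\delta w_z|^2)$ is independent of $z$, we have $\limsup_L\mu(\|\chi w\|_L^2)\leq C\eps$. We conclude by \eqref{eq:lip}, Lemma \ref{lem:thermo} and dominated convergence, as $\eps$ is arbitrary.
\end{proof}

\begin{lemma}\label{lem:stress}
Let $\mu$ be shift-invariant with $\mu(E_0)<\infty$, and let $\vartheta>0$ be a random variable. Suppose that
\begin{equation}\label{eq:ibp}
\mu\big(\chi(\vartheta)(f_z\,g+\vartheta\,\partial_{q_z}g)\big)=0
\end{equation}
for all $z$, all $\chi\in C_c^1(\R)$ and all local $C^1$ functions $g=g(q)$ which are bounded together with their gradients. Then, almost surely,
\[
[\sigma_0]=\vartheta\,D_F\psi(F,1/\vartheta),\qquad[V]\in\partial_\beta\psi(F,1/\vartheta).
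\]
\end{lemma}

\begin{proof}
Normalise $q_0=0$, noting that $0\notin B_L^\circ$. Let $\mathcal F_L$ be generated by $\vartheta$ and the positions outside $B_L^\circ$, and let $\varrho$ be the conditional law of the positions in $B_L^\circ$. Apply \eqref{eq:ibp} to products of a function of the inside positions and a function of the outside ones. Almost surely,
\[
\int(\vartheta\nabla g-g\nabla H_L)\,d\varrho=0\quad\text{for all }g\in C_c^1 .
\]
Thus $\exp(H_L/\vartheta)\varrho$ has zero distributional gradient, and $\varrho$ has density proportional to $\exp(-H_L/\vartheta)$. Consequently
\[
\mu(\Av_L\sigma_z\,|\,\mathcal F_L)=\vartheta\,D_A\psi_L(q+A,1/\vartheta)\big|_{A=0},\qquad
\mu(L^{-d}H_L\,|\,\mathcal F_L)=\partial_\beta\psi_L(q,1/\vartheta).
\]
The variables $[\sigma_0]$ and $[V]$ do not change when finitely many positions are altered, so they are $\mathcal F_L$-measurable for every $L$. The two left-hand sides therefore converge to them in $L^1(\mu)$.

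Pass to a subsequence along which these convergences, and those of Lemma \ref{lem:affine} for rational $(A,\beta)$, hold almost surely. Since $\|q\|_L$ is almost surely bounded, \eqref{eq:lip} extends the latter to all $(A,\beta)$ simultaneously. By the concavity properties in Lemma \ref{lem:finite} and the differentiability of $\psi$ in $F$, we can pass to the limit on the right-hand sides.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:equil}]\quad

\underline{Step 1}: \emph{Invariance under collisions.}
The Hamiltonian flow and the collisions preserve Lebesgue measure. The difference $\Ent(\Pi_b\rho)-\Ent(\rho)$ is the relative entropy of $\rho$ with respect to $\Pi_b\rho$. By Pinsker's inequality, it is at least $\frac12\|\Pi_b\rho-\rho\|_{L^1}^2$. Duhamel's formula and the concavity of $\Ent$ thus give the usual entropy production bound
\begin{equation}\label{eq:production}
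\Ent(\rho^N_t)\geq\Ent(\rho^N_0)+\frac{r_N}2\int_0^t\sum_b\|\Pi_b\rho^N_\tau-\rho^N_\tau\|_{L^1}^2\,d\tau .
\end{equation}
On the other hand, $\Ent(\rho_t^N)\leq CN^d$. To see this, fix a spanning tree of the discrete torus. Apply \eqref{eq:gibbs} with the product density under which the momenta and the increments of $q$ along the tree are standard Gaussians, and the position of the root is Gaussian with variance $N^{d+2}$.

It follows that, for continuous $\zeta(t,x)$ and bounded continuous local $g$,
\begin{equation}\label{eq:inv}
\Big|\int\zeta\,(\Pi_bg-g)\,d\cM_N\Big|\leq Cr_N^{-1/2}\to0 .
\end{equation}
Hence almost every $\mu_{t,x}$ is invariant under each $\Pi_b$, and so under the action of $O(d)$ on each bond. The element $-I$ exchanges two momenta. Therefore $\mu_{t,x}$ is also invariant under finite permutations of the momenta, with the positions kept fixed.

\underline{Step 2}: \emph{The entropy inequality.}
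For $\lambda=(w,\beta',\beta)\in\R^d\times(0,\infty)^2$, define the local function
\[
g_{L,\lambda}=\frac{\beta'}2\Av_L|p_z-w|^2+\frac d2\log\frac{2\pi}{\beta'}+\beta L^{-d}H_L(q)-\psi_L(q,\beta).
\]
Given the positions outside $B_L^\circ$, the function $\exp(-L^dg_{L,\lambda})$ is a probability density for the positions in $B_L^\circ$ and the momenta in $B_L$. Fix a finite set $\mathcal J$ of parameters which contains $(0,\eps,\eps)$.

Let $N\geq L^2$ and place $\lfloor N/L\rfloor^d$ disjoint translates of $B_L$ on the discrete torus. The set $\Sigma$ of sites outside their interiors has at most $CN^d/L$ elements, and it is connected because $d\geq2$. We define a density $\pi$ in two stages.
\begin{itemize}
\item The increments of $q$ along a spanning tree of $\Sigma$, and the momenta at sites belonging to no box, are independent centred Gaussians of variance $L$. The root is treated as in Step 1.
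\item Given these variables, the boxes are independent. Each has the translate of the density $|\mathcal J|^{-1}\sum_{\lambda\in\mathcal J}\exp(-L^dg_{L,\lambda})$.
\end{itemize}
The first stage contributes at most $CN^dL^{-1}\log L+C\log N$ to $-\EE\log\pi$. Apply \eqref{eq:gibbs} and average over all translations of the family of boxes. Uniformly in $t$, as $N\to\infty$,
\[
N^{-d}\Ent(\rho^N_t)\leq\EE\Av_N\min_{\lambda\in\mathcal J}g_{L,\lambda}(\tau_z\omega(t))+\frac{\log|\mathcal J|}{L^d}+C\frac{\log L}L+o(1).
\]
By \eqref{eq:bounds}, $\min_{\mathcal J}g_{L,\lambda}\leq C(\eps)+\eps\Av_LE_z$. By Lemma \ref{lem:affine}, as $L\to\infty$ the function $g_{L,\lambda}$ converges in $L^1(dt\,dx\,\mu_{t,x})$ to
\[
g_\lambda=\frac{\beta'}2\big(d\theta+|u-w|^2\big)+\frac d2\log\frac{2\pi}{\beta'}+\beta[V]-\psi(F,\beta).
\]
So \eqref{eq:production} and \eqref{eq:fatou} give, for every time interval $I$,
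\[
|I|\,s^{\rm in}\leq\int_I\!\int_Q\mu_{t,x}\Big(\min_{\mathcal J}g_\lambda\Big)\,dxdt+C\eps .
\]
Let $\mathcal J$ increase to a dense set, using monotone convergence, and then let $\eps\to0$. We obtain
\[
|I|\,s^{\rm in}\leq\int_I\!\int_Q\mu_{t,x}\Big(\inf_\lambda g_\lambda\Big)\,dxdt .
\]
Since $g_{(u,\beta,\beta)}=\beta e-\Psi(F,\beta)$, the infimum is at most $s(F,e)$. This proves (a). The infimum equals $-\infty$ where $\theta=0$. Hence $\theta>0$ almost surely under almost every $\mu_{t,x}$.

\underline{Step 3}: \emph{The positions are in equilibrium at temperature $\theta$.}
Following an idea of \cite{OVY,FFL}, we transfer equilibrium from the momenta to the positions by means of the Hamiltonian dynamics. Let $g$ and $\chi$ be as in Lemma \ref{lem:stress}. Take a cube $B$ of $n$ sites, centred at $0$ and containing the sites on which $g$ depends. Denote means over $B$ by a subscript $B$, and put
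\[
v_z=p_z-p_B,\qquad\theta_B=\frac1{dn}\sum_{z\in B}|v_z|^2,\qquad\Phi=\chi(\theta_B)\,g\,v_0 .
\]
Since $\sum_z\partial_{q_z}g=0$, we have
\begin{equation}\label{eq:LPhi}
\cL\Phi=\chi g\,(f_0-f_B)+\sum_{z\in B}(v_0\otimes v_z)\Big(\chi\,\partial_{q_z}g+\frac2{dn}\chi'g\,f_z\Big),
\end{equation}
with $\chi$ and $\chi'$ evaluated at $\theta_B$. Because $\chi$ has compact support, $\Phi$ is bounded and $\cL\Phi$ has linear growth. For $\zeta\in C^1_c(Q_T)$,
\[
\int\zeta\Big(\cL\Phi+\frac{r_N}N\cS\Phi\Big)d\cM_N=-\frac1N\int\partial_t\zeta\,\Phi\,d\cM_N .
\]
By \eqref{eq:inv}, $\mu=\mu_{t,x}$ satisfies $\mu(\cL\Phi)=0$ for almost every $(t,x)$. Working with countable dense families, we may take the null set independent of $g$, $\chi$ and $B$.

Let $C_{zz'}$ be the conditional expectation of $v_z\otimes v_{z'}$ given $q$ and $\theta_B$. Collisions within $B$ preserve $\mu$, $q$, $p_B$ and $\theta_B$. Permutation invariance shows that $C_{zz'}$ takes one value $C'$ for $z=z'$ and one value $C''$ for $z\neq z'$. From $\sum_zv_z=0$ we get $C'+(n-1)C''=0$, and clearly $\operatorname{tr}C'=d\theta_B$. Invariance under $O(d)$ on one bond shows that $C'-C''$ is a multiple of the identity. Hence
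\[
C_{0z}=\frac{n\,\theta_B}{n-1}\Big(\delta_{0z}-\frac1n\Big)I ,
\]
and \eqref{eq:LPhi} turns into
\[
\mu\Big(\chi g\,(f_0-f_B)+\frac{n\,\theta_B}{n-1}\Big(\chi\,\partial_{q_0}g+\frac2{dn}\chi'g\,(f_0-f_B)\Big)\Big)=0 .
\]
Now let $n\to\infty$. In $L^1(\mu)$ we have $\theta_B\to\theta$, and $f_B\to0$ because the sum of the forces telescopes. This gives \eqref{eq:ibp} with $\vartheta=\theta$, first for $z=0$ and then, by shift invariance, for all $z$.

\underline{Step 4}: \emph{The currents.}
Put $\beta=1/\theta$. By Lemma \ref{lem:stress}, $e=[V]+d/(2\beta)$ belongs to $\partial_\beta\Psi(F,\beta)$. Thus $(F,e)\in\mathcal O$, $\beta=\beta(F,e)$ and $[\sigma_0]=S(F,e)$. Finally, by permutation invariance,
\[
\mu\big(V_a(\delta q_0)\cdot p_a\big)=\lim_{L\to\infty}\mu\big(V_a(\delta q_0)\cdot\Av_Lp_z\big)=\mu\big([V_a(\delta q_0)]\cdot u\big).
\]
Multiplying by $a$ and summing gives $\mu(J_0)=\mu([\sigma_0]^Tu)$. This proves (b).
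\end{proof}

\section{A G\aa rding-type inequality for the limit}\label{sec:garding}

The inequalities of \cite{KS,GVK} are stated for energies which are smooth and strongly quasiconvex everywhere, which cannot be expected of $\Psi$. In addition, $\nu$ is generated by random maps. We therefore prove the version that we need. Quadratic growth permits a short argument.

\begin{lemma}\label{lem:garding}
For a stable classical solution, there are constants such that, for all $t\in[0,T]$ and $\ph\in H^1(Q;\R^d)$,
\[
\int_Q|\nabla\ph|^2dx\leq C_1\int_QG_{t,x}(\nabla\ph)\,dx+C_0\int_Q|\ph|^2dx .
\]
\end{lemma}

\begin{proof}
By compactness, the strong quasiconvexity constant $c_0$ is uniform on the range of $(\bar F,\bar\beta)$. Taylor's formula for small $\xi$, and Lemma \ref{lem:thermo} for the other $\xi$, give
\[
|G_{t,x}(\xi)|\leq C|\xi|^2,\qquad|G_{t,x}(\xi)-G_{t,x'}(\xi)|\leq C|x-x'||\xi|^2 .
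\]
Divide $Q$ into cubes $P$ of side $h$ with centres $x_P$. Let $Y$ be the set of points within $\eps h$ of their boundaries, so that $|Y|\leq2d\eps$. By averaging over translations, the grid can be placed so that
\[
\int_Y|\nabla\ph|^2\leq2d\eps\int_Q|\nabla\ph|^2 .
\]
Choose cut-offs $\chi_P\in C_c^\infty(P)$, equal to $1$ on $P\setminus Y$, with $|\nabla\chi_P|\leq C/(\eps h)$. Then
\begin{align*}
\int_QG_{t,x}(\nabla\ph)
&\geq\sum_P\int_PG_{t,x_P}\big(\nabla(\chi_P\ph)\big)-Ch\int_Q|\nabla\ph|^2-C\int_Y\Big(|\nabla\ph|^2+\frac{|\ph|^2}{\eps^2h^2}\Big)\\
&\geq(c_0-Ch-C\eps)\int_Q|\nabla\ph|^2-\frac C{\eps^2h^2}\int_Q|\ph|^2 .
\end{align*}
In the second line we applied strong quasiconvexity on each $P$. It remains to fix $h$ and $\eps$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:garding}]
Let $y_{N,L}(t,\cdot)$ be the multilinear interpolant whose value at $z/N$ is the average of $q_{z'}(t)/N$ over $z'\in z+B_L$. On each cell, each column of $\nabla y_{N,L}$ is a convex combination of the block averages of the same column of $\nabla q$ at the vertices. Under $\mu_{t,x}$, all these block averages converge to $F$ as $L\to\infty$.

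By a diagonal argument we can therefore choose $L_N\to\infty$, with $L_N/N\to0$, such that the periodic random maps $\ph_N=y_{N,L_N}-\bar y$ have the following property. The distribution of $(t,x,\nabla\ph_N)$ under $d\mathbb P\,dxdt$ converges to that of $(t,x,F-\bar F)$ under $dt\,dx\,\nu_{t,x}$. By Jensen's inequality, also
\[
\EE\int_Q|\nabla\ph_N(t)|^2dx\leq C,\qquad\EE\int_Q|\ph_N(t)|^2dx\leq m_N(t)+o(1).
\]

We remove the concentrations of $\nabla\ph_N$ by truncation and projection, as in \cite{Kr,KS}. All norms below refer to $d\mathbb P\,dxdt$. Put $\xi_N=\nabla\ph_N\mathbf 1_{\{|\nabla\ph_N|\leq M_N\}}$. Let $M_N\to\infty$ so slowly that the second moments of $\xi_N$ converge to that of the limit distribution. Then $|\xi_N|^2$ is uniformly integrable, and $\xi_N-\nabla\ph_N\to0$ in $L^{3/2}$.

For each time and each realisation, let $\tilde\ph_N$ be the solution with zero mean of $\Delta\tilde\ph_N=\dv\xi_N$ on $Q$. The operator $\xi_N\mapsto(\tilde\ph_N,\nabla\tilde\ph_N)$ is bounded on $L^r$ for $1<r<\infty$. Hence
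\begin{equation}\label{eq:close}
\nabla\tilde\ph_N-\nabla\ph_N\to0,\qquad\tilde\ph_N-\Big(\ph_N-\int_Q\ph_N\Big)\to0\qquad\text{in }L^{3/2}.
\end{equation}
A sequence has uniformly integrable squares exactly when it is the sum of a sequence bounded in $L^4$ and a sequence which is arbitrarily small in $L^2$. So $|\tilde\ph_N|^2+|\nabla\tilde\ph_N|^2$ is uniformly integrable. Together with \eqref{eq:close}, this gives, for every time interval $I$,
\[
\limsup_{N\to\infty}\EE\int_I\!\int_Q|\tilde\ph_N|^2dxdt\leq\int_Im\,dt .
\]
It also shows that the integrals of $|\nabla\tilde\ph_N|^2$ and $G_{t,x}(\nabla\tilde\ph_N)$ converge to the corresponding integrals against $\nu$. Apply Lemma \ref{lem:garding} to $\tilde\ph_N$, integrate over $I$, take expectations and let $N\to\infty$. Since $I$ is arbitrary, the proposition follows.
\end{proof}

\section{Well-prepared data and stable materials}\label{sec:example}

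\begin{lemma}\label{lem:data}
Every stable classical solution admits initial laws satisfying {\rm(H4)} and \eqref{eq:prepared}.
\end{lemma}

\begin{proof}
All barred quantities are taken at $t=0$. Put $L=\lfloor\sqrt N\rfloor$ and place $\lfloor N/L\rfloor^d$ disjoint translates of $B_L$ on the torus. Outside their interiors, let the $q_z$ be independent and uniform on $N\bar y(z/N)+[0,1]^d$. These variables have zero entropy. Given them, distribute the positions in the box with corner $z_0$ according to the Gibbs law at inverse temperature $\bar\beta(z_0/N)$, independently for different boxes. Let the $p_z$ be independent Gaussians with mean $\bar u(z/N)$ and covariance $I/\bar\beta(z/N)$.

As in the proof of Lemma \ref{lem:thermo}, on each box $\psi_L(q,\cdot)-\psi(\bar F(z_0/N),\cdot)$ tends to zero locally uniformly. The convergence is uniform over the boxes and their boundary data. By concavity and the smoothness of $\psi$ at stable states, the derivatives at $\bar\beta(z_0/N)$ converge in the same sense. The conditional potential energy and entropy per site of a box are $\partial_\beta\psi_L$ and $\beta\partial_\beta\psi_L-\psi_L$. Adding the contribution of the momenta gives the required limits for momentum, energy and entropy.

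Poincar\'e's inequality on each box gives $m_N(0)\leq CL^2/N^2$. The limit of $\nabla q_z$ then follows by summation by parts.
\end{proof}

We finish with a class of potentials for which stability can be checked. Taking $v$ radial below gives frame-indifferent springs, which may have a positive rest length and any number of wells.

\begin{proposition}\label{prop:example}
Let $\mathcal R=\{\be_1,\dots,\be_d\}$ and, up to an additive constant,
\[
V(\xi)=\sum_{a\in\mathcal R}\Big(\frac12|\xi_a|^2+v(\xi_a)\Big),\qquad v\in C_c^\infty(\R^d).
\]
For every $n\geq3$ there is $\beta_0>0$ such that $\Psi$ is $C^n$ on $\Rdd\times(0,\beta_0)$ and $\Psi-\frac14\beta|F|^2$ is convex in $F$ there. In particular, all these states are stable.
\end{proposition}

\begin{proof}
Let $L$ be even. Consider the Gibbs measure on configurations $q_z=Fz+\beta^{-1/2}\phi_z$, with $\phi$ $L$-periodic and taken modulo constants. Let $\psi_L^\#(F,\beta)$ be $-L^{-d}$ times the logarithm of its partition function in the variables $q$.

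\underline{Step 1}: \emph{Convexity.}
As in \cite{CD}, we integrate out the even sites. For $z$ even, let $\sD\phi_z=(\phi_{z\pm a}-\phi_z^*)_{\pm,a}$, where $\phi^*_z$ is the mean of $\phi$ over the $2d$ neighbours of $z$. Put $\xi_z=\sD\phi_z+\sqrt\beta(\pm Fa)_{\pm,a}$. Up to an explicit factor depending on $\beta$, the weight of the odd sites is
\[
\exp\Big(-\sum_{z\text{ even}}\big(\tfrac12|\xi_z|^2+h_\beta(\xi_z)\big)\Big),\qquad
h_\beta(\xi)=-\log\EE_Z\exp\Big(-\sum_{\pm,a}\beta\,v\Big(\pm\frac{\xi_{\pm,a}-Z}{\sqrt\beta}\Big)\Big),
\]
where $Z$ is a centred Gaussian with covariance $I/(2d)$.

All derivatives of $h_\beta(\xi)$ in $(\xi,\beta)$ are bounded, locally uniformly in $\beta$. For $\beta\leq1$, the last exponent is $O(\beta)$ and its gradient in $\xi$ is $O(\sqrt\beta)$. Its Hessian is bounded, and vanishes outside an event of probability $O(\beta^{d/2})$. Hence $|D_\xi^2h_\beta|\leq C\beta$. By periodicity,
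\[
\sum_{z\text{ even}}|\xi_z|^2=\sum_{z\text{ even}}|\sD\phi_z|^2+\beta L^d|F|^2 .
\]
If $C\beta\leq\frac12$, then $\frac14|\xi|^2+h_\beta(\xi)$ is convex. Marginals of log-concave functions are log-concave \cite{BL}, so $\psi_L^\#-\frac14\beta|F|^2$ is convex in $F$.

\underline{Step 2}: \emph{Uniform regularity.}
Write $\lambda=(F,\beta)$ and $k(\sD\phi_z,\lambda)=h_\beta(\xi_z)$. Up to explicit smooth terms, $D_\lambda\psi_L^\#$ is half the Gibbs expectation of $\partial_\lambda k(\sD\phi_z,\lambda)$. In the spirit of \cite{FS,AD}, we compute this expectation as a long-time average along the Langevin dynamics on the odd sites,
\[
d\phi=-\sD^*\big(\sD\phi+D_\xi k(\sD\phi,\lambda)\big)\,dt+\sqrt2\,dB,\qquad\phi(0)=0 .
\]
By uniform convexity, this process is ergodic modulo constants.

The symbol of $\sD$ is smooth, and its modulus is comparable to the distance from the zero frequency of the sublattice. So $\hat\sD\hat\sD^*/(i\tau+|\hat\sD|^2)$ satisfies the conditions of the Marcinkiewicz multiplier theorem. By transference \cite{Gr}, the solution of $\dot w+\sD^*\sD w=\sD^*b$ with $w(0)=0$ obeys
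\[
\|\sD w\|_r\leq C_r\|b\|_r,\qquad1<r<\infty .
\]
Here the norms are averaged over the sublattice and over a time interval $(0,t)$, and $C_r$ is independent of $L$ and $t$.

A derivative $w$ of $\phi$ of order $j\geq1$ in $\lambda$ solves this equation pathwise, with $b=-D_\xi^2k\,\sD w+b_j$. The term $b_j$ is a polynomial with bounded coefficients in the lower $\lambda$-derivatives of $\sD\phi$, of total order at most $j$. Choose $\beta_0$ so that $C_r|D_\xi^2k|\leq\frac12$ for $2\leq r\leq2n$. Induction and H\"older's inequality give $\|\sD w\|_{2n/j}\leq C$ for $1\leq j\leq n$.

The space-time average of $\partial_\lambda k(\sD\phi,\lambda)$ thus has $n$ derivatives which are bounded uniformly in $L$, $t$ and the realisation, locally in $\lambda$. Taking expectations and letting $t\to\infty$, we find that $D_\lambda\psi_L^\#$ is precompact in $C^{n-1}_{\rm loc}$.

\underline{Step 3}: \emph{Identification of the limit.}
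The law of the odd sites is a log-concave perturbation of the Gaussian with weight $\exp(-\frac14\sum|\sD\phi_z|^2)$. By the Brascamp--Lieb inequality \cite{BL}, the centred absolute moments of a linear functional $\sum c_z\cdot\sD\phi_z$ are at most those of a Gaussian with variance $2\sum|c_z|^2$. These functionals have mean zero by shift invariance. For $z$ even, the conditional density of $\phi_z-\phi_z^*$ is bounded by a multiple of that of $Z$. So all moments of $\nabla q_z$ are bounded uniformly in $L$.

The same inequality shows that block averages of $\phi_{z+a}-\phi_{z-a}$ over even $z$ tend to zero in mean square as the block grows, uniformly in $L$. By shift invariance, this holds for odd $z$ as well.

Let $\mu$ be a weak limit of the periodic Gibbs measures, with $p=0$. It is shift-invariant, has $[\nabla q_0]=F$ almost surely, and satisfies \eqref{eq:ibp} with $\vartheta=1/\beta$. By Lemma \ref{lem:stress}, any limit of $D_F\psi_L^\#$ equals $D_F\psi$, and any limit of $\partial_\beta\psi_L^\#$ lies in $\partial_\beta\psi$. A concave function whose superdifferential has a continuous selection is differentiable. Therefore $D_\lambda\psi_L^\#\to D_\lambda\psi$, and both conclusions pass to the limit.
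\end{proof}

\begin{remark}
For these potentials, Theorem \ref{teo:main} applies to every classical solution with $\bar\beta<\beta_0$, whatever the size of the deformation. In this regime, thermal fluctuations make the free energy convex although $V$ need not be. The full generality of quasiconvexity is relevant to crystals at low temperature. There, the results of \cite{ABKM} suggest that states near the ground state are stable, but we have not proved this.
\end{remark}

\end{document}
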